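\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newcommand{\g}{\Gamma}
\newcommand{\A}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\z}{\mathbb Z}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\seg}{seg}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The Bost conjecture for linear groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bost conjecture predicts the $K$-theory of the Banach algebra $\ell^1(\g)$ of a countable group $\g$. We prove it, with coefficients and for all unconditional completions, for every countable group that is linear over a field. It follows that finitely generated linear groups with the rapid decay property satisfy the Baum--Connes conjecture. The main step is a reduction to cell stabilizers for actions on CAT(0) complexes, which requires neither properness nor local finiteness.
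\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove the Bost conjecture with coefficients for all countable linear groups.

Let $\g$ be a countable group, $B$ a separable $\g$-$C^*$-algebra, and $\A(\g)$ an unconditional completion of $\mathbb C\g$, such as $\ell^1(\g)$ (see Section 2). Lafforgue \cite{La02} constructed an assembly map
$$\mu_\A: K^{top}_*(\g;B)\longrightarrow K_*(\A(\g,B)).$$
The Bost conjecture with coefficients asserts that $\mu_{\ell^1}$ is an isomorphism. We say that $\g$ has \emph{property (B)} if $\mu_\A$ is an isomorphism for every $\A$ and every $B$.

\begin{theorem}\label{linear}
Every countable subgroup of $GL_k(K)$, for any $k$ and any field $K$, has property (B).
\end{theorem}

Lafforgue established property (B) for groups with a suitable \emph{proper} action. His theorem covers closed subgroups of reductive groups over local fields, groups acting properly on uniformly locally finite, weakly geodesic, strongly bolic spaces, and, by way of Higson--Kasparov \cite{HK}, a-T-menable groups. Bartels, Echterhoff and L\"uck \cite{BEL} showed that the Bost conjecture with coefficients passes to directed colimits. For general linear groups, Guentner, Higson and Weinberger \cite{GHW} proved that the Baum--Connes assembly map is split injective, and that it is bijective when $k=2$. To our knowledge, surjectivity of $\mu_{\ell^1}$ has remained open for $k\geq 3$, already for $SL_3(\z[t])$. For a recent introduction to these assembly maps, see \cite{Va}.

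Our strategy resembles the one Lafont and Ortiz \cite{LO} use for hyperbolic reflection groups. They let the group act on a nonpositively curved complex, assemble its $K$-theory from the cell stabilizers, and locate the cokernel of an assembly map on specific subgroups, namely stabilizers of geodesics. For integral group rings this reduction rests on theorems of Farrell and Jones. For completed group rings we have to prove the reduction itself. It turns out that only the cell stabilizers matter.

Throughout, a \emph{CAT(0) $\g$-complex} is a CAT(0) piecewise Euclidean polyhedral complex with finitely many isometry types of cells, on which $\g$ acts by cellular isometries. Stabilizers and links may be infinite.

\begin{theorem}\label{vanishing}
Let $\Delta$ be a CAT(0) $\g$-complex, $\A(\g)$ an unconditional completion, and $B$ a Banach algebra with an isometric $\g$-action. If $K_*(\A(\g_z,B))=0$ for every $z\in \Delta$, then $K_*(\A(\g,B))=0$.
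\end{theorem}

In Section 2 we explain why this gives the following.

\begin{corollary}\label{inherit}
If all point stabilizers of a CAT(0) $\g$-complex have property (B), then so does $\g$.
\end{corollary}

The proof of Theorem \ref{vanishing} comes down to three tasks:
\begin{enumerate}
\item construct a function on $\Delta$ whose increments are almost invariant, and which can be decreased at unit rate until a \emph{compact} set is reached (Section 3),
\item show that a class represented by idempotents of bounded norm and small displacement in $\Delta$ comes from the cell stabilizers (Section 5), and
\item use the function from (1) to represent every class in this way (Section 6).
\end{enumerate}
The operator algebras involved are set up in Section 4. Linear groups are treated in Section 7, and the Appendix follows the argument through for two of them.

Several ingredients are borrowed. Conjugating a complex of $\ell^1$-chains by exponential weights, and allowing representations of small exponential growth, is Lafforgue's method \cite{La02}. The algebra $\cD$ of Section 5 is a variant of one due to Kasparov and Skandalis \cite{KS}. The use of valuations in Section 7 follows \cite{AS} and \cite{GHW}. The main new point is (1). In a locally finite complex the distance to a base point serves this purpose, but in general balls are not compact. We replace them by almost convex compact sets, produced by iterating a contraction as in Hutchinson's construction of attractors \cite{Hu}.

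\section{Unconditional completions.}

An \emph{unconditional completion} $\A(\g)$ is the completion of $\mathbb C\g$ in an algebra norm satisfying $\|f_1\|\le\|f_2\|$ whenever $|f_1|\le |f_2|$ pointwise. If $\g$ acts isometrically on a complex Banach algebra $B$, then $\A(\g,B)$ is the completion of the skew group ring in the norm
$$\Big\|\sum b_g\,g\Big\|=\Big\|\sum\|b_g\|\,g\Big\|_{\A(\g)}.$$
Each element is the limit of its finite truncations. For $H\le\g$ the restricted norm is again unconditional, and $\A(H,B)$ is the closed subalgebra of elements supported on $H$.

The functor $\A(\g,-)$ preserves homotopies. It also preserves short exact sequences, as one sees by lifting each coefficient with at most twice its norm. The cone extension therefore gives
\begin{equation}\label{susp}
K_i(\A(\g,C_0(\R,B)))\cong K_{i+1}(\A(\g,B)).
\end{equation}
We freely use the standard properties of the $K$-theory of Banach algebras \cite{Bl}, including its continuity under closures of directed unions.

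A separable $\g$-$C^*$-algebra is \emph{weakly contractible} if it is $KK^F$-equivalent to $0$ for every finite $F\le\g$. We need three published facts.

\begin{enumerate}[(F1)]
\item $B\mapsto K_*(\A(\g,B))$ is a functor on the category $KK^\g$. The map $\mu_\A$ is natural, and it is an isomorphism when $B$ is proper \cite[Sections 1.5--1.7]{La02}.
\item Discrete subgroups of $SL_k(\R)$ have property (B) \cite[Th\'eor\`eme 0.0.2]{La02}.
\item Every $B$ lies in an exact triangle $B'\to B\to B''$ in $KK^\g$, where $B''$ is weakly contractible and $B'$ belongs to the localizing subcategory generated by the algebras induced from finite subgroups. The functor $K_*^{top}(\g;-)$ is homological, commutes with countable direct sums, and vanishes on weakly contractible algebras \cite{MN}.
\end{enumerate}

\begin{proposition}\label{criterion}
The group $\g$ has property (B) if and only if $K_*(\A(\g,B))=0$ for every $\A$ and every weakly contractible $B$.
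\end{proposition}

\begin{proof}
Necessity is immediate from (F3). Conversely, $K_*(\A(\g,-))$ is homological, by exactness and homotopy invariance, and it commutes with countable direct sums, by continuity. So the algebras for which $\mu_\A$ is an isomorphism form a localizing subcategory. It contains $B'$ by (F1) and $B''$ by hypothesis, hence it contains $B$.
\end{proof}

Weak contractibility passes to subgroups, so Corollary \ref{inherit} follows from Theorem \ref{vanishing}. By continuity, the proposition also shows that property (B) passes to increasing unions of groups.

Finally, we record that idempotents can be taken to decay exponentially.

\begin{lemma}\label{decay}
Let $B$ be unital. Every idempotent in $\A(\g,B)$ has the same $K_0$-class as an idempotent $p$ with the following property. There is a finite symmetric set $S\ni 1$ such that $p$ is supported on $\langle S\rangle$, and $\|e^{\alpha\ell}p\|<\infty$ for some $\alpha>0$. Here $\ell$ is the word length for $S$, and $e^{\alpha\ell}p$ is the pointwise product.
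\end{lemma}

\begin{proof}
Approximate the given idempotent by an element $a$ supported on a finite symmetric set $S\ni 1$, with $\|a^2-a\|<1/4$. For small $\alpha$ this inequality persists in the algebra norm $f\mapsto\|e^{\alpha\ell}f\|$. The power series
$$p=\tfrac12+(a-\tfrac12)\big(1+4(a^2-a)\big)^{-1/2}$$
then converges in that norm to an idempotent. If the approximation is good enough, then $p$ is close to the given idempotent in $\A(\g,B)$, and hence conjugate to it.
\end{proof}

\section{An almost invariant potential.}

Let $\Delta$ be a CAT(0) $\g$-complex. Fix a vertex $o$ and put $r(z)=d(z,o)$. We use the convexity of the metric and the comparison inequality \cite[II.1--II.2]{BH}
\begin{equation}\label{cn}
d(z,x_t)^2\le(1-t)d(z,x_0)^2+t\,d(z,x_1)^2-t(1-t)d(x_0,x_1)^2
\end{equation}
for a geodesic $(x_t)_{0\le t\le1}$. Applying \eqref{cn} twice to the midpoint of $[w,y]$ gives
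\begin{equation}\label{quad}
d(w,y)^2+d(x,z)^2\le d(w,x)^2+d(x,y)^2+d(y,z)^2+d(z,w)^2.
\end{equation}

Let $\gamma(z,y,t)$ be the point reached by moving from $z$ towards $y$ for time $t\geq0$ at unit speed, stopping at $y$. It is $1$-Lipschitz in $t$. It is $1$-Lipschitz in $y$, being the projection of $y$ to a ball about $z$. It is $2$-Lipschitz in $z$: compare points dividing $[y,z]$ and $[y,z']$ in the same ratio, and then slide along $[y,z']$ by at most $d(z,z')$.

\begin{proposition}\label{potential}
Let $S\ni1$ be a finite symmetric subset of $\g$, let $C=\max_{s\in S}r(so)$, and let $0<\delta<1$. There exist a function $\rho:\Delta\to[0,\infty)$, a compact set $Y\subset\Delta$, and a map $\Phi:\Delta\times[0,1/\delta]\to\Delta$, not necessarily continuous, such that:
\begin{enumerate}[(a)]
\item $\rho$ is $10$-Lipschitz, and $\rho-9r$ is bounded.
\item For $s\in S$, the function $\rho\circ s-\rho$ has absolute value at most $9C+1$, and varies by at most $\delta$ on sets of diameter at most $1$.
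\item $\Phi(z,0)=z$, and $d(\Phi(z,t),\Phi(z',t'))\le10(d(z,z')+|t-t'|)+\delta$.
\item $\rho(\Phi(z,t))\le\rho(z)+\delta$. If $\Phi(z,t)\notin Y$, then $\rho(\Phi(z,t))\le\rho(z)-t+\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We will choose $T\ge\max(1/\delta,2C+2)$ large, and then $\epsilon\in(0,1)$ small. Let $W$ be the closed ball of radius $10T$ about $o$.

\vskip 5pt

\noindent{\bf Claim 1:} There is a compact set $X$, with $o\in X\subset W$, such that $SX\cap W$ and all geodesics between points of $X$ lie within $\epsilon$ of $X$.

\vskip 5pt

Let $\pr$ be the projection onto $W$, and let $\lambda$ be the geodesic homothety about $o$ with ratio $1-\eta$, where $\eta=\epsilon/20T$. For a compact set $Z$, let $\seg Z$ be the union of all geodesics with endpoints in $Z$. It is compact, being a continuous image of $Z\times Z\times[0,1]$. Put
$$X_0=\{o\},\qquad X_{j+1}=\lambda\big(\seg(\pr(SX_j))\big).$$
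The operations $Z\mapsto SZ$, $\pr$ and $\seg$ do not increase Hausdorff distances, and $\lambda$ multiplies them by at most $1-\eta$. So $X_j$ and $X_{j+1}$ are at Hausdorff distance at most $10T(1-\eta)^j$, which is below $\epsilon/2$ for large $j$. Since $\lambda$ moves points of $W$ by at most $\epsilon/2$, the set $X=X_j$ satisfies the Claim.

\vskip 5pt

Write $a(z)=d(z,X)\le r(z)$, and choose for each $z$ a nearest point $\bar z\in X$. Define $\epsilon_1>0$ by $\epsilon_1^2=(400T^2+8T)\sqrt\epsilon$.

\vskip 5pt

\noindent{\bf Claim 2:} If $r(z),r(z')\le4T$, then $r(\bar z)\le r(z)+\epsilon_1$ and $d(\bar z,\bar z')\le d(z,z')+2\epsilon_1$.

\vskip 5pt

For $x\in X$, every point of $[\bar z,x]$ is at distance at least $a(z)-\epsilon$ from $z$. So its squared distance from $z$ is at least $a(z)^2-8T\epsilon$. Now \eqref{cn} with $t=\sqrt\epsilon$ yields
$$d(z,x)^2\ge a(z)^2+d(\bar z,x)^2-\epsilon_1^2.$$
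Taking $x=o$ gives the first inequality. Adding the instances for $(z,\bar z')$ and $(z',\bar z)$, and applying \eqref{quad} to $z,\bar z,\bar z',z'$, gives $d(\bar z,\bar z')^2\le d(z,z')^2+2\epsilon_1^2$. This proves the Claim.

\vskip 5pt

Fix smooth functions $q,\chi$ on $[0,\infty)$ such that
\begin{itemize}
\item $q=0$ on $[0,1]$, $\;0\le q'\le9$, and $q'=9$ on $[2,\infty)$,
\item $\chi=1$ on $[0,3]$, $\;-2\le\chi'\le0$, and $\chi=0$ on $[4,\infty)$.
\end{itemize}
Define
$$Q(r,a)=Tq(r/T)+\chi(r/T)\min(a,4T),\qquad\rho(z)=Q(r(z),a(z)).$$
The function $Q$ is nondecreasing and $1$-Lipschitz in $a$. The derivative $\partial_rQ$ takes values in $[0,9]$, vanishes for $r\le T$, is at least $1$ for $r\ge2T$, and is $O(1/T)$-Lipschitz in $(r,a)$. Property (a) follows.

For (b), put $r_s(z)=r(sz)$, so that $|r_s-r|\le C$. Suppose $r_s(z)\le4T$. Then the points of $X$ nearest to $z$ and to $sz$ lie within $8T+2C$ of $o$, so their translates by $s^{\pm1}$ lie in $W$. Claim 1 gives $|a(sz)-a(z)|\le\epsilon$. If instead $r_s(z)>4T$, then $Q(r_s(z),\cdot)$ is constant. Hence $\rho\circ s-\rho$ is everywhere within $\epsilon$ of
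$$Q(r_s,a)-Q(r,a)=(r_s-r)\,\omega,\qquad\omega=\int_0^1\partial_rQ\big((1-u)r+ur_s,\,a\big)\,du.$$
This gives the bound $9C+1$. The function $\omega$ is $O(1/T)$-Lipschitz and vanishes where $r\le T-C$.

Let $d(z,z')\le1$. By \eqref{quad}, applied to $z,o,s^{-1}o,z'$ and again with $z,z'$ exchanged, the values of $r_s^2-r^2$ at $z$ and $z'$ differ by at most $C^2+1$. Therefore
$$|(r_s-r)(z)-(r_s-r)(z')|\cdot(r_s+r)(z)\le C^2+1+2C.$$
Unless $\omega$ vanishes at both points, we have $r(z)\ge T-C-1$. So the variation in (b) is at most $2\epsilon+O(1/T)$, with an implied constant depending only on $C$. This is at most $\delta$ for $T$ large and $\epsilon$ small.

Now let $Y=\seg X$, and define
$$z_1=\gamma\big(z,\bar z,\,t\chi(r(z)/T)\big),\qquad\Phi(z,t)=\gamma(z_1,o,t).$$
Since $t\le T$, the function $t\chi(r/T)$ is $2$-Lipschitz on $\Delta$. If $r(z)\ge4T$ then $z_1=z$, whichever point is used in place of $\bar z$. So Claim 2 and the Lipschitz bounds for $\gamma$ give $d(z_1,z_1')\le5d(z,z')+|t-t'|+2\epsilon_1$ in all cases. Property (c) follows once $4\epsilon_1\le\delta$.

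For (d), Claim 2 and convexity give $r(z_1)\le r(z)+\epsilon_1$. Moving towards $o$ increases $a$ by at most $\epsilon$, by Claim 1 and convexity. Writing $r,a$ for their values at $z$, we obtain
$$\rho(\Phi(z,t))\le Q\big((r-t)_+,\,(a-t\chi(r/T))_+\big)+9\epsilon_1+\epsilon.$$
We require $9\epsilon_1+\epsilon\le\delta$. The first term on the right is at most $\rho(z)$. It is at most $\rho(z)-t$ if $r\ge3T$, and also if $r\le3T$ and $a\ge t$. In the remaining case $z_1=\bar z\in X$, so $\Phi(z,t)\in Y$.
\end{proof}

\section{Chains and operators.}

Pass to the barycentric subdivision of $\Delta$, and let $N=\dim\Delta$. Each vertex now has a $\g$-invariant \emph{type} in $\{0,\dots,N\}$, and the vertices of a simplex have distinct types. In particular, stabilizers of simplices are stabilizers of points.

Order the vertices of each simplex by type. This identifies a $j$-simplex affinely with $\{1\ge x_1\ge\dots\ge x_j\ge0\}$. Cutting along the hyperplanes $x_i\in\frac1n\z$ and $x_i-x_{i'}\in\frac1n\z$ gives the edgewise subdivision $\Delta_n$ of $\Delta=\Delta_1$, which is $\g$-invariant. After rescaling by $n$, its simplices have shapes in a finite list independent of $n$. So there is $\Lambda\ge1$ such that, for every $n$, the simplices of $\Delta_n$ have diameter at most $\Lambda/n$ and its barycentric coordinates are $\Lambda n$-Lipschitz.

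Put $c=1/(\Lambda(N+1))$. For $z\in\Delta$, choose a vertex $\nu(z)$ of $\Delta_n$ whose coordinate at $z$ is maximal. The open ball of radius $c/n$ about $z$ lies in the open star of $\nu(z)$. Covering a compact set by finitely many open balls of this radius, we see that \emph{$\nu$ maps compact sets to finite sets}.

Let $\Sigma$ be the set of simplices of $\Delta_n$, oriented $\g$-invariantly. Write $\hat\sigma$ for the barycenter of $\sigma$, $\partial$ for the boundary operator, and $\pi(g)$ for the permutation matrix of $g$.

\begin{lemma}\label{chains}
There is a number $M_0$, depending only on $\Delta$, with the following property. Let $\Phi:\Delta\times[0,t_0]\to\Delta$ satisfy Proposition \ref{potential}(c) with $\delta\le c/2n$. Then, for the integers $j\geq 0$ for which the times below lie in $[0,t_0]$, there are chain maps $f_j$ and maps $h_j$ of degree $1$ on $C_*(\Delta_n)$ such that:
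\begin{enumerate}
\item $f_0=1$ and $\partial h_j+h_j\partial=f_j-f_{j+1}$,
\item $f_j\sigma$ and $h_j\sigma$ have $\ell^1$-norm at most $M_0$,
\item every vertex of a simplex occurring in $f_j\sigma$ (resp.\ $h_j\sigma$) has the form $\nu(\Phi(z,t))$, with $z\in\sigma$ and $t=j/n$ (resp.\ $t\in[j/n,(j+1)/n]$).
\end{enumerate}
The same holds with $[0,\infty)$ in place of $[0,t_0]$.
\end{lemma}

\begin{proof}
Take the complex of prisms $\sigma\times[j/n,(j+1)/n]$. Subdivide it barycentrically until $d(z,z')+|t-t'|<c/20n$ on each simplex. The number of subdivisions needed is independent of $n$. The $\Phi$-images of the vertices of a simplex are then less than $c/n$ apart. So the open stars of their $\nu$-images have a common point, and $\nu\circ\Phi$ defines a simplicial map to $\Delta_n$.

Composing with the subdivision chain map gives $f_j$ and, with the usual signs, $h_j$. The vertex $\nu(z)$ belongs to the smallest simplex containing $z$. So $f_0$ fixes the vertices and carries each simplex into itself, and induction on dimension gives $f_0=1$.
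\end{proof}

Now fix $\A$ and $B$. Let $\mathcal M$ be the Banach algebra of $\Sigma\times\Sigma$ matrices over $B$ with finite norm $\sup_{\sigma'}\sum_\sigma\|T(\sigma,\sigma')\|$. Let $\g$ act on the entries only, and put
$$\cL=\A(\g,\mathcal M).$$
An element of $\cL$ has entries $T(\sigma,\sigma';g)\in B$. We call $d(\hat\sigma,g\hat\sigma')$ the \emph{displacement} of this entry. Displacements are subadditive under multiplication. Multiplying the entries by scalars of modulus at most $1$ does not increase the norm.

Let $\|T\|'$ be the norm of $T$ after each entry is multiplied by $1+n\cdot(\text{displacement})$. This is an algebra norm. Let $\cL'\subset\cL$ be the completion, in this norm, of the elements with finite support in $\g$ on which it is finite. Let $\cK\subset\cL$ and $\cK'\subset\cL'$ be the closures of the sets of elements with finitely many nonzero rows. Since columns are summable, these are two-sided ideals.

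When $B$ is unital, we regard scalar matrices as elements of $\cL$ supported at $1\in\g$. From now on, \emph{constants} may depend on $\Delta$, $\A$, $B$ and the given $K$-theory data, but not on $n$ or $\delta$.

\section{The contribution of the cell stabilizers.}

For a nonempty set $I\subset\{0,\dots,N\}$, the simplices $\zeta$ of $\Delta$ of type $I$ have disjoint open stars. Let $\cK_I\subset\cK$ consist of the $T$ such that, for every nonzero entry $T(\sigma,\sigma';g)$, the points $\hat\sigma$ and $g\hat\sigma'$ lie in one and the same such star. This is a closed subalgebra, and $\cK_I=\bigcap_{i\in I}\cK_{\{i\}}$.

\begin{lemma}\label{morita}
The inclusion of any diagonal corner induces an isomorphism $K_*(\A(\g,B))\cong K_*(\cK)$, independent of the corner. Moreover
$$K_*(\cK_I)\cong\bigoplus_\zeta K_*(\A(\g_\zeta,B)),$$
where $\zeta$ runs over representatives of the orbits of simplices of type $I$.
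\end{lemma}

\begin{proof}
Let $F$ be a finite set of simplices in $\Sigma$ whose barycenters lie in stars of type $I$, and let $E_F$ be the corresponding diagonal projection. The subalgebras $E_F\cK_I$ have dense directed union in $\cK_I$. The homomorphisms $T\mapsto TE_F+uT(1-E_F)$, for $0\le u\le1$, deform $E_F\cK_I$ onto $E_F\cK_IE_F$.

For $\sigma\in F$, say that $\hat\sigma$ lies in the star of $g_\sigma\zeta_\sigma$, with $\zeta_\sigma$ one of the representatives. The entry $(\sigma,\sigma';g)$ is allowed exactly when $\zeta_\sigma=\zeta_{\sigma'}$ and $g\in g_\sigma\g_{\zeta_\sigma}g_{\sigma'}^{-1}$. So conjugation by the diagonal matrix $(g_\sigma)$ identifies $E_F\cK_IE_F$ with a finite sum of matrix algebras over the $\A(\g_\zeta,B)$. Now pass to the limit over $F$. The argument for $\cK$ is the same, with no condition on the entries.
\end{proof}

Choose an odd integer $m>N$. For $x=(x_0,\dots,x_{m-1})\in\R^m$, let $I(x)$ be the set of $i\le N$ for which $x_i=\max(x_0,\dots,x_N)$. Define
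$$\cD=\{f\in C_0(\R^m,\cK)\;:\;f(x)\in\cK_{I(x)}\text{ for all }x\}.$$
The filtration in the next proof plays the role of the spectral sequence of cell stabilizers in \cite{LO}.

\begin{lemma}\label{filtration}
Under the hypothesis of Theorem \ref{vanishing}, $K_*(\cD)=0$.
\end{lemma}

\begin{proof}
Each set $\Omega_I=\{x:I(x)=I\}$ is open and convex in its affine span. Let $\cD_j$ be the ideal of functions that vanish wherever $|I(x)|>j$, so that $\cD_0=0$ and $\cD_{N+1}=\cD$. Restriction gives a map
$$\cD_j\longrightarrow\bigoplus_{|I|=j}C_0(\Omega_I,\cK_I)$$
with kernel $\cD_{j-1}$. A compactly supported $\cK_I$-valued function on $\Omega_I$ extends, without increase of norm, to one supported in the open set $\{x:I(x)\subset I\}$. So the map is onto. Its target has trivial $K$-theory by Lemma \ref{morita}, and we conclude by induction on $j$.
\end{proof}

Fix a smooth map $\beta:\R^m\to U(k)$ that generates $K_1(C_0(\R^m))$ and equals $1$ outside the ball of radius $1/(4(N+1))$. By Bott periodicity, the product with $\beta$ is an isomorphism $K_0(\cK)\to K_1(C_0(\R^m,\cK))$. Call a class in $K_0(\cK)$ \emph{local} if its product with $\beta$ lies in the image of $K_1(\cD)$.

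\begin{proposition}\label{local}
Let $B$ be unital and $M>0$. For all sufficiently large $n$, the following holds. Let $P,P_0\in\cL'$ be idempotents with $\|P\|',\|P_0\|'\le M$ and $P-P_0\in\cK$. If all nonzero entries of $P_0$ have displacement zero, then $[P]-[P_0]\in K_0(\cK)$ is local.
\end{proposition}

\begin{proof}
Define $\tau:\Delta\to\R^m$ by letting $\tau_i(z)$ be the barycentric coordinate of $z$ at the vertex of type $i$ of its simplex in $\Delta$, or zero if there is none. This map is Lipschitz and $\g$-invariant. For $x\in\R^m$ and $0\le\vartheta\le1$, let $u=u_\vartheta(x)\in M_k(\cL)$ be the diagonal matrix with entries $\beta(x-\vartheta\tau(\hat\sigma))$. It is norm continuous in $(x,\vartheta)$ and equals $1$ for large $x$. The elements $u^{\pm1}$ are uniformly bounded and commute with $P_0$. Since $\|P\|'\le M$, we have $\|[u^{\pm1},P]\|=O(1/n)$, uniformly in $x$ and $\vartheta$.

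Let $P^\flat$ be obtained from $P$ by deleting the entries of displacement at least $c/2$. Then $\|P-P^\flat\|=O(1/n)$ and $P^\flat-P_0\in\cK$. For $R$ on the segment from $P$ to $P^\flat$, put
\begin{align*}
w&=(1+R(u-1))(1+P_0(u^{-1}-1)),\\
w'&=(1+P_0(u-1))(1+R(u^{-1}-1)).
\end{align*}
The two factors involving $P_0$ are inverse to each other. The two factors involving $R$ are inverse to each other up to $O(1/n)$. Hence $ww'-1$ and $w'w-1$ are $O(1/n)$. Furthermore,
\begin{equation}\label{w}
\begin{aligned}
w-1&=(R-P_0)(1+P_0(u^{-1}-1))(u-1),\\
w'-1&=(1+P_0(u-1))(R-P_0)(u^{-1}-1)
\end{aligned}
\end{equation}
lie in $M_k(C_0(\R^m,\cK))$. So for large $n$, $w$ defines a class in $K_1(C_0(\R^m,\cK))$ that is independent of $R$ and $\vartheta$. For $R=P$ and $\vartheta=0$, it is the usual representative of the product of $[P]-[P_0]$ with $\beta$.

Now take $R=P^\flat$ and $\vartheta=1$. Consider an entry $(\sigma,\sigma';g)$ of either element in \eqref{w} that is nonzero at $x$. Its displacement is less than $c/2$, and $|x-\tau(\hat\sigma')|\le1/(4(N+1))$. Some coordinate of $\tau(\hat\sigma')$ is at least $1/(N+1)$. So for each $i\in I(x)$ we get $\tau_i(g\hat\sigma')\ge1/(2(N+1))$. The corresponding vertex of type $i$ therefore has positive coordinate at $\hat\sigma$ as well. Thus $w-1$ and $w'-1$ lie in $M_k(\cD)$, and $w$ is invertible over the unitization of $\cD$.
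\end{proof}

\section{The deformation and the vanishing theorem.}

Let $B$ be unital. The dimension of simplices gives a notion of degree for elements of $\cL$, $\cL'$ and their quotients. Let $P\in\cL$ be an idempotent of degree $0$, with even and odd dimensional parts $P^{ev}$ and $P^{odd}$. Let $F$ be an odd invertible element of $P(\cL/\cK)P$. Choose lifts $U\in P^{odd}\cL P^{ev}$ of $FP^{ev}$ and $V\in P^{ev}\cL P^{odd}$ of $F^{-1}P^{odd}$. Since $U^2=V^2=0$, the element $R=(1-V)(1+U)(1-V)$ is invertible. Modulo $\cK$ we have $RP^{ev}=U=P^{odd}R$. The index of $F$ is
\begin{equation}\label{index}
\ind F=[RP^{ev}R^{-1}]-[P^{odd}]\in K_0(\cK).
\end{equation}
As usual, it does not depend on the lifts, and it is constant along norm continuous paths of pairs $(P,F)$. It vanishes if $F$ lifts to an odd invertible element of $P\cL P$.

\begin{lemma}\label{invertible}
For each $M$ there are $\varepsilon(M)>0$ and $M'$ with the following property. In any of the algebras above, let $P,a,b$ have degrees $0,-1,1$ and norms at most $M$. Suppose that
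$$P^2=P,\qquad a^2=0,\qquad ab+ba=1,\qquad\|[P,a]\|\le\varepsilon(M).$$
Then $P(a+b)P$ is invertible in the corner of $P$, with inverse of norm at most $M'$.
\end{lemma}

\begin{proof}
We have
$$(P(a+b)P)^2=P+(PbP)^2+P\big([a,P]a+[a,P]b+b[P,a]\big)P.$$
The element $PbP$ raises degree, so it is nilpotent of order bounded in terms of $N$. Hence $P+(PbP)^2$ has an inverse bounded in terms of $M$ and $N$. The remaining term has norm at most $3M^3\varepsilon(M)$.
\end{proof}

\begin{proposition}\label{control}
Let $B$ be unital and $p\in\A(\g,B)$ an idempotent. There is a constant $M$ such that, for every $n\ge\Lambda$, the class $[p]\in K_0(\cK)$ equals $[P]-[P_0]$ for idempotents satisfying the hypotheses of Proposition \ref{local}.
\end{proposition}

\begin{proof}
We may assume that $p$, $S$, $\ell$, $\alpha$ are as in Lemma \ref{decay}. Let $C=\max_{s\in S}r(so)$, and choose $\theta_0\in(0,1]$ with $\theta_0(9C+1)\le\alpha/2$. Fix $n\ge\Lambda$. Take $\rho,\Phi,Y$ from Proposition \ref{potential}, for some $\delta\le c/2n$ that will be chosen small in terms of $n$.

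We write $\rho(\sigma)$ for $\rho(\hat\sigma)$, and put $\rho_g=\rho\circ g-\rho$. Since $\rho_{gh}=\rho_g\circ h+\rho_h$, for $g\in\langle S\rangle$ we have $|\rho_g|\le(9C+1)\ell(g)$, and $\rho_g$ varies by at most $\delta\ell(g)$ on each simplex of $\Delta_n$.

For a matrix $T$ and $\theta\ge0$, let $T_\theta$ have entries
$$T_\theta(\sigma,\sigma';g)=e^{\theta(\rho(\sigma)-\rho(\sigma'))}\,T(\sigma,\sigma';g).$$
This is conjugation by a diagonal matrix, so it respects products. Put
$$\tilde p=\sum_g p(g)\,\pi(g)\,g.$$
For $0\le u\le\theta_0$, the coefficient of $g$ in $\tilde p_u$ has norm at most $e^{\alpha\ell(g)/2}\|p(g)\|$. So $(\tilde p_u)$ is a norm continuous path of idempotents of degree $0$, bounded by a constant. All their nonzero entries have displacement zero. For $0\le\theta\le n$, the elements $\partial_\theta$ form a norm continuous path, and $\|\partial_\theta\|'$ is bounded by a constant because $\rho$ is $10$-Lipschitz.

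\vskip 5pt

\noindent{\bf Claim 1:} $[\tilde p_{\theta_0},\partial_{\theta_0}]=0$. For fixed $n$, we have $\|[\tilde p_u,\partial_\theta]\|'\to0$ as $\delta\to0$, uniformly in $0\le u\le\theta_0\le\theta\le n$.

\vskip 5pt

Both $\partial_\theta\tilde p_u$ and $\tilde p_u\partial_\theta$ have their nonzero entries at the triples $(g\sigma,\sigma';g)$ with $\sigma$ a facet of $\sigma'$. The entry of the first is that of the second multiplied by
$$\exp\big((\theta-u)(\rho_g(\sigma)-\rho_g(\sigma'))\big).$$
This factor is $1$ if $\theta=u$. In general, we find that $\|[\tilde p_u,\partial_\theta]\|'$ is at most a constant times
$$\|e^{\alpha\ell}p\|\cdot\sup_{l\ge0}\,(e^{n\delta l}-1)e^{-\alpha l/2},$$
and the Claim follows.

\vskip 5pt

\noindent{\bf Claim 2:} For small $\delta$, there are elements of degree $1$ as follows:
\begin{itemize}
\item a continuous path $b(\theta)\in\cL/\cK$, for $\theta_0\le\theta\le n$, with $\partial_\theta b(\theta)+b(\theta)\partial_\theta=1$, whose norm has a bound that may depend on $n$ but not on $\delta$,
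\item an element $b'\in\cL'/\cK'$, with $\partial_nb'+b'\partial_n=1$, whose norm is bounded by a constant.
\end{itemize}

\vskip 5pt

Apply Lemma \ref{chains} to $\Phi$. Suppose that $\sigma$ occurs in $f_j\sigma'$ or $h_j\sigma'$, and write one of its vertices as $\nu(\Phi(z,t))$ with $z\in\sigma'$. Then $d(\hat\sigma,\Phi(z,t))\le2\Lambda/n$ and $d(z,\hat\sigma')\le\Lambda/n$. Hence
$$\rho(\sigma)-\rho(\sigma')\le\rho(\Phi(z,t))-\rho(z)+30\Lambda/n,\qquad d(\hat\sigma,\hat\sigma')\le10t+(3\Lambda+1)/n.$$
Only finitely many simplices have all their vertices in $\nu(Y)$. If $\sigma$ is not one of these, we can choose the vertex so that $\Phi(z,t)\notin Y$. By Proposition \ref{potential}(d), there is therefore a constant $M_1$ such that, for $\theta\le n$:
\begin{itemize}
\item $\|(h_j)_\theta\|\le M_1$ and $\|(f_j)_\theta\|\le M_1$,
\item after finitely many rows are deleted, $(f_j)_\theta$ has norm at most $M_1e^{-\theta j/n}$.
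\end{itemize}

Put $H^J=\sum_{j<J}h_j$, so that $\partial H^J+H^J\partial=1-f_J$. Choose a constant positive integer $J_0$ with $(10J_0+3\Lambda+2)M_1e^{-J_0}\le1/2$. Let $J_1=\lceil nJ_0/\theta_0\rceil$, and require $J_1/n\le1/\delta$. Then $(f_{J_0})_n$ has norm at most $1/2$ in $\cL'/\cK'$. Likewise $(f_{J_1})_\theta$ has norm at most $1/2$ in $\cL/\cK$ for $\theta_0\le\theta\le n$. As the $f_j$ commute with $\partial$, the elements
$$b(\theta)=(H^{J_1})_\theta\big(1-(f_{J_1})_\theta\big)^{-1},\qquad b'=(H^{J_0})_n\big(1-(f_{J_0})_n\big)^{-1}$$
satisfy the required identities and bounds. Continuity in $\theta$ holds because $H^{J_1}$ and $f_{J_1}$ have bounded displacement. This proves the Claim.

\vskip 5pt

\noindent{\bf Claim 3:} $F_0=\tilde p_{\theta_0}(\partial_{\theta_0}+b(\theta_0))\tilde p_{\theta_0}$ has index $[p]$.

\vskip 5pt

Apply Lemma \ref{chains} to the map $(z,t)\mapsto\gamma(z,o,t)$ on $\Delta\times[0,\infty)$, and call the resulting homotopies $\bar h_j$. The chain $\bar h_j\sigma'$ vanishes once $j/n\ge r(\hat\sigma')+\Lambda/n$. Before that, its simplices satisfy $r(\hat\sigma)\le r(\hat\sigma')-j/n+O(1)$. Put $h=\sum_j\bar h_j$. Since $\rho-9r$ is bounded, a geometric series shows that $h_{\theta_0}\in\cL$.

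Adjoin to $\Sigma$ a $\g$-fixed element $*$ of dimension $-1$, with $\rho(*)=0$. Extend $\partial$ by the augmentation, and put $h(*)=o$. Then $\partial h+h\partial=1$ exactly. The augmented $\partial_{\theta_0}$ is bounded, because $\rho\ge0$, and it commutes with the augmented $\tilde p_{\theta_0}$. By Lemma \ref{invertible}, the augmented element $\tilde p_{\theta_0}(\partial_{\theta_0}+h_{\theta_0})\tilde p_{\theta_0}$ is invertible before passing to the quotient. So its index is zero.

The augmentation changes $\partial_{\theta_0}$ and $h_{\theta_0}$ in finitely many rows, and adds a diagonal corner $p$ to the odd part of the idempotent. By \eqref{index}, the unaugmented element has index $[p]$. Finally, join $h_{\theta_0}$ to $b(\theta_0)$ by a straight line in $\cL/\cK$. Since $[\tilde p_{\theta_0},\partial_{\theta_0}]=0$, Lemma \ref{invertible} applies along this line, whatever the norms are. This proves the Claim.

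\vskip 5pt

We now deform the triple $(\tilde p_{\theta_0},\partial_{\theta_0},b(\theta_0))$ in three steps:
\begin{enumerate}
\item $(\tilde p_u,\partial_{\theta_0},b(\theta_0))$, with $u$ decreasing from $\theta_0$ to $0$,
\item $(\tilde p,\partial_\theta,b(\theta))$, with $\theta$ increasing from $\theta_0$ to $n$,
\item $(\tilde p,\partial_n,b)$, with $b$ moving linearly from $b(n)$ to $b'$.
\end{enumerate}
Along this path the norms in $\cL/\cK$ have a bound independent of $\delta$. By Claim 1 we can take $\delta$ so small that Lemma \ref{invertible} applies throughout. By Claim 3, the element $F=\tilde p(\partial_n+b')\tilde p$ then has index $[p]$.

The final triple is bounded by a constant in $\cL'/\cK'$. After decreasing $\delta$ if necessary, Lemma \ref{invertible} bounds $F^{-1}$ by a constant there. So the lifts $U,V$ in \eqref{index} can be chosen in $\cL'$, with norms bounded by a constant. The idempotents $P=R\tilde p^{\,ev}R^{-1}$ and $P_0=\tilde p^{\,odd}$ have the required properties.
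\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
By \eqref{susp} it suffices to treat $K_0$. Let $B^+$ be the unitization of $B$. A class $\xi\in K_0(\A(\g,B))$ is a difference of classes of idempotents in $\A(\g,M_j(B^+))$, for some $j$. Apply Propositions \ref{control} and \ref{local} with coefficients in $M_j(B^+)$. For large $n$ they show that $\xi$ is local over $B^+$.

The split extension $0\to B\to B^+\to\mathbb C\to0$ induces compatible split extensions of the algebras $\cD$ and $C_0(\R^m,\cK)$. Projecting to the summands belonging to $B$, we see that $\xi$ is local over $B$. By Lemma \ref{filtration}, its product with $\beta$ is zero. Hence $\xi=0$, by Bott periodicity and Lemma \ref{morita}.
\end{proof}

\section{Linear groups.}

Let $v$ be a discrete valuation on a field $K$. The Euclidean building of $SL_k(K)$ for $v$ is a CAT(0) complex with finitely many shapes of cells, whatever the residue field is. On the stabilizer of any point, the valuations of the matrix entries are bounded below \cite[Section 6.9 and Chapter 11]{AB}. A finite product of such buildings is a CAT(0) $\g$-complex for every countable $\g\le SL_k(K)$.

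\begin{proof}[Proof of Theorem \ref{linear}]
Property (B) passes to increasing unions, so in each step below we may assume that $\g$ is finitely generated. Since $GL_k$ embeds in $SL_{k+1}$, we may also assume $\g\le SL_k(K)$.

Suppose first that $K$ is a prime field. If $K$ is finite then so is $\g$, and (F2) applies. If $K=\mathbb Q$, then $\g\le SL_k(\z[1/a])$ for some $a\geq 2$. Let $\g$ act on the product of the buildings for the primes dividing $a$. The entries of a point stabilizer have bounded denominators, so the stabilizer is discrete in $SL_k(\R)$. By (F2) and Corollary \ref{inherit}, $\g$ has property (B).

In general we may take $K$ to be finitely generated. It is then a finite extension of $K_0(t_1,\dots,t_j)$, with $K_0$ a prime field, and we may assume $j\ge1$. Restricting scalars, and enlarging $k$, we obtain
$$\g\le SL_k\big(K_0[t_1,\dots,t_j,1/f]\big)$$
for some nonzero polynomial $f$. Let $\g$ act on the product of the buildings for the valuation $-\deg$ and for the valuations at the irreducible factors of $f$.

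Let $H$ be a point stabilizer. There is an integer $l$ such that the entries of all elements of $H$ have the form $f_1/f^l$, with $f_1$ a polynomial of bounded degree. So the $K_0$-span of $H$ is a finite dimensional algebra, on which $H$ acts faithfully by left multiplication. Thus $H$ is linear over $K_0$, and has property (B) by the first case. Corollary \ref{inherit} completes the proof.
\end{proof}

If a finitely generated group has the rapid decay property, then for large $s$ its Sobolev space $H^s(\g)$ is an unconditional completion, and $K_*(H^s(\g))\to K_*(C_r^*\g)$ is an isomorphism \cite{La00}. The composite of this map with $\mu_{H^s}$ is the Baum--Connes assembly map \cite[Section 1.7]{La02}. We obtain:

\begin{corollary}
Every finitely generated linear group with the rapid decay property satisfies the Baum--Connes conjecture (without coefficients).
\end{corollary}

Theorem \ref{linear} can in turn be fed back into Corollary \ref{inherit}. Artin groups of spherical type are linear \cite{CW}. They are the point stabilizers in the Deligne complex of a general Artin group, and this complex has a CAT(0) piecewise Euclidean metric in the two cases below \cite{CD}.

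\begin{corollary}
Two-dimensional Artin groups and Artin groups of type FC have property (B).
\end{corollary}

\section{Appendix: two examples.}

We indicate what the argument does for two groups, one in each characteristic.

\subsection{The group $SL_3(\mathbb F_p[x,y])$.}
Only the valuation $-\deg$ is needed. Its building has dimension two. The stabilizers are finite, since there are finitely many polynomials of bounded degree. So one application of Corollary \ref{inherit} gives property (B). The residue field $\mathbb F_p(x/y)$ is infinite, so every ball of radius at least an edge length contains infinitely many simplices. With a potential depending only on $r$, the rows to be deleted in Claim 2 of Proposition \ref{control} would fill such a ball. The compact set $Y$ is what makes them finite in number.

\subsection{The group $SL_3(\z[t])$.}
This group is not a-T-menable, as it contains $SL_3(\z)$. It is not discrete in any $GL_k(\R)$, as it contains a free abelian group of infinite rank. Again we use the building for $-\deg$, now with residue field $\mathbb Q$. Here both links and stabilizers are infinite, and the standard vertex has stabilizer $SL_3(\z)$. The entries of any stabilizer $H$ are integer polynomials of bounded degree. So the additive span of $H$ is a free abelian group of finite rank, and $H$ embeds in some $SL_k(\z)$. Property (B) follows from (F2) and Corollary \ref{inherit}.

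\end{document}
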